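\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\dl}{\partial}
\newcommand{\Bb}{\mathcal B}

\begin{document}

\title[Length of a shortest closed geodesic]{Length of a shortest closed geodesic in manifolds with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every $n\geq 10$ and every $L$, a Riemannian metric on $S^3\times D^{n-3}$ with strictly convex boundary, diameter at most $1$, and no closed geodesic of length at most $L$. So the diameter version of Gromov's question on the shortest closed geodesic has a negative answer for non-contractible manifolds with convex boundary.

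As a consequence, on the closed manifolds $S^3\times S^{n-3}$, $n\geq14$, no function of the diameter and the volume bounds the least length of a closed geodesic of index at most $2$, although the Lusternik--Fet theorem always provides such a geodesic.
\end{abstract}
\maketitle

\section{Introduction}

This paper is devoted to the following theorem. Closed geodesics are always non-constant, and $\ell$ denotes length.

\begin{theorem}\label{main}
Let $n\geq 10$ and $L>0$. There is a Riemannian metric on $S^3\times D^{n-3}$ with strictly convex boundary and diameter at most $1$ for which every closed geodesic is longer than $L$. If $n\geq 11$, the volume can be taken to be at most $1$ as well.
\end{theorem}

\begin{remark}
When the boundary is convex, Morse theory on the free loop space works as it does on a closed manifold, and so does the proof of the Lusternik--Fet theorem (see \cite{Kl}). If the first non-zero homotopy group is $\pi_q$, there is a closed geodesic of index at most $q-1$. In particular, the metrics above do have closed geodesics.
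\end{remark}

For closed manifolds we obtain the following.

\begin{corollary}\label{closed}
Let $n\geq 14$ and $L>0$. There is a Riemannian metric on $S^3\times S^{n-3}$ with diameter and volume at most $1$ for which every closed geodesic of length at most $L$ has index at least $n-11\geq3$.
\end{corollary}

Thus the Lusternik--Fet theorem, with its index estimate, has no quantitative version in terms of the diameter, the volume and the diffeomorphism type.

\begin{remark}
The closed manifolds of Corollary~\ref{closed} have short closed geodesics of high index. We do not settle whether the diameter of a closed manifold bounds the length of its shortest closed geodesic when the index is unrestricted. Theorem~\ref{main} shows that a proof of such a bound would have to use the absence of boundary in an essential way.
\end{remark}

M.~Gromov \cite{Gr} asked for a bound $c(n)\operatorname{vol}^{1/n}$ on the length of a shortest closed geodesic. The companion question asks for a bound $c(n)\operatorname{diam}$. Both hold on the $2$-sphere by C.~Croke \cite{Cr}, although $c(2)=2$ is too small for the diameter \cite{BCK}. For simply connected manifolds of higher dimension there are bounds under assumptions on the sectional curvature \cite{NR1}, under positive Ricci curvature \cite{Ro2}, and for manifolds with controlled covers \cite{Zh}. N.~Wu and Z.~Zhu \cite{WZ} proved a bound for $4$-manifolds with $|Ric|\leq3$ in terms of the volume and the diameter. They use the quantitative Morse theory of A.~Nabutovsky and R.~Rotman \cite{NR3} to bound the Lusternik--Fet level, so their geodesic has index at most $q-1$. Without curvature assumptions, the diameter is known to bound the length of some stationary geodesic net \cite{NR2} and of some geodesic loop \cite{Ro1}.

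The closest negative results concern sweepouts. S.~Frankel and M.~Katz \cite{FK} and Y.~Liokumovich \cite{Li} constructed discs and $2$-spheres of small diameter that cannot be swept out by short loops. O.~Alshawa and H.~Y.~Cheng \cite{AC} constructed such $3$-spheres with small diameter and small volume. These results make a min-max level large, but they do not exclude short closed geodesics, even stable ones. In our examples every short loop contracts freely without growing. By the methods of \cite{NR3}, this must fail badly once a base point is fixed. A gap of this kind between free and based contractions was found for group presentations by M.~Bridson and T.~Riley \cite{BR}.

We now outline the proof, starting with two definitions.

\begin{definition}[Height of a family]
A \emph{contraction} of a loop is a path in the free loop space from it to a constant loop. The \emph{height} $|P|$ of a compact family $P$ of loops is the largest length in it. The family \emph{peaks} at $\ga$ if the height is attained at only one parameter, the loop there is $\ga$, and this maximum is nondegenerate.
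\end{definition}

\begin{definition}[Cancelling disc]
Let $\ga_-$ and $\ga_+$ be prime closed geodesics of indices $i$ and $i+1$, where $i\in\{0,1\}$. A \emph{cancelling disc} for them is a family of loops parametrized by $D^{i+1}$ which peaks at $\ga_+$, at an interior point, and whose restriction to $\dl D^{i+1}$ peaks at $\ga_-$.
\end{definition}

Fix $L\geq1$. We call a compact orientable manifold with strictly convex boundary \emph{regular} if its closed geodesics of length at most $3L$ are nondegenerate and have the same indices as the underlying prime ones, and these prime geodesics are simple and pairwise disjoint. The next theorem realizes the cancellation of critical points of Morse functions (see \cite{Mi}) for closed geodesics, at the cost of one dimension.

\begin{theorem}\label{cancel}
Let $\de L^2$ be smaller than a suitable absolute constant, and let $W$ be regular, of dimension at least $8$. Suppose that finitely many disjoint pairs $(\ga_-,\ga_+)$ have cancelling discs, and that $\ell(\ga_+)\leq e^{3\de}\ell(\ga_-)<3L$. Then for every $\eta>0$ there is a regular manifold $W'$, diffeomorphic to $W\times[0,1]$ with rounded corners, with the following properties.
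\begin{itemize}
\item[A.] $W'$ contains $W$, with its metric changed by at most $\eta$ and only near $\dl W$, and lies in the $6$-neighbourhood of $W$. The closed geodesics of length at most $3L$ in $W'$ are those of $W$ other than the $\ga_\pm$ and their iterates. Their indices are unchanged.
\item[B.] Each cancelling disc with $i=0$ is homotopic with fixed ends, by a homotopy of height less than $\ell(\ga_+)+\eta$, to a path of height less than $\ell(\ga_-)+\eta$.
\end{itemize}
\end{theorem}

We will build an $8$-manifold of bounded diameter whose short closed geodesics can all be removed by two applications of Theorem~\ref{cancel}. To control them we use a vector field $V$. Write $\kappa(\xi)=\frac12(\mathcal L_Vg)(\xi,\xi)$ for unit vectors $\xi$. Along every closed geodesic,
\begin{equation}\label{zero}
\int\kappa(\dot\ga)=\int\langle V,\dot\ga\rangle'=0.
\end{equation}
Our flow expands at a tiny rate at most. Outside a thin neighbourhood of a $4$-dimensional, almost nonpositively curved \emph{core}, it contracts. By \eqref{zero} the short closed geodesics lie in the core, where their indices are at most $2$.

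We start from a large $3$-sphere and add shortcuts, which grow slowly under the flow and finally merge with existing paths. They create new closed geodesics. Each new local minimum receives its own cylinder, along which it contracts with almost no increase in length. The cylinders are very long, so they need shortcuts too, and we repeat. The point is that every generation flows into the previous one in about the same time. Hence the cost of contracting a loop stays close to a factor $e^{\de}$, while each generation shrinks the diameter of the sphere by a factor $e^{-\de/2}$. The shortcuts of the last generation contract under the flow, so no short closed geodesic runs through them.

\subsection{Structure of this paper}
Section~\ref{s2} describes the core and classifies its short closed geodesics. Section~\ref{s3} shows how to add one generation. Section~\ref{s4} contains the proofs of Theorem~\ref{cancel}, Theorem~\ref{main} and Corollary~\ref{closed}.

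\section{The core and its closed geodesics}\label{s2}

Given $L$, choose $\de$ small and $R$ large, and then an integer $J$ with $4Re^{-(J-1)\de/2}\leq1$. Next choose positive numbers
\[
\ep,\quad w,\quad \mu,\quad r_0,\ r_1,\ \dots,\ r_J,\quad \rho
\]
in this order, each sufficiently small in terms of all the previous constants. For $0\leq j\leq J$ put
\[
L_j=10\cdot2^{J-j}R,\qquad \de_j=\de+20j\ep<2\de,\qquad T_j=\de_j/\rho,\qquad t_0=10L_0 .
\]
The letter $C$ denotes absolute constants. The word \emph{bounded} and the symbol $O(\cdot)$ refer to constants that depend only on the parameters chosen before $\mu$. The letter $\eta$ denotes a number that can be taken arbitrarily small at the moment it is used.

The core consists of \emph{nodes} joined by \emph{necks}. Locally it is the product of a time axis, with coordinate $t$, and a $3$-dimensional \emph{slice}. We first give it a metric $G$.

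\subsection*{Necks}
The nodes are joined as in the Klein combination of hyperbolic manifolds. Let $y$ be a Busemann function on hyperbolic $3$-space of curvature $-w^{-2}$. Take the union of the horoball $\{y\leq5w\}$ and the $w$-neighbourhood of a geodesic issuing from its centre. The convex hull of this union differs from it by a bounded set. If $d$ is the distance to the hull, then $\cosh(d/w)$ is strictly convex outside the hull. We smooth this function on a compact set \cite{GW} and compose it with a convex function. This gives a smooth $\psi\geq0$ which vanishes near the hull and is convex on $\{\psi\leq2\}$ for every metric $C^1$-close to the hyperbolic one.

Outside a set of diameter $Cw$, called a \emph{foot}, $\{\psi\leq1\}$ consists of two parts. One is a horoball, on which $\psi=\psi(y)$. The other is a tube with metric
\[
h_0=\cosh^2(r/w)\,dx^2+dr^2+w^2\sinh^2(r/w)\,d\vartheta^2,
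\]
on which $\psi=\psi(r)$. A neck consists of two such tubes of length $Cw$, glued along a cross-section. Let $\ph=\ph(x)$ increase from $0$ to $1$ in the middle of the neck and be constant on its two end segments, which are longer than $w$. On $\R\times{}$neck put
\begin{equation}\label{neck}
G=dt^2+E\,(2m\,dt\,d\ph+F^2d\ph^2)+h_0,
\end{equation}
with bounded constants $m$ and $F$. The neck is \emph{static} if $E=1$ and $|m|\leq F$. It is \emph{growing} if $E=e^{2\rho t}$ and $|m|\leq e^{-\ep}F$.

\subsection*{Nodes}
Let $\sigma(y)$ be convex, even, smooth away from $0$, equal to $|y|$ near $0$, and equal to $e^{|y|/w}$ for $|y|\geq2w$. There are three kinds of node, each with a large parameter $A$.

\emph{The sphere.} On the round $3$-sphere of radius $R$ take the Killing field $\dl_t$ that rotates the two complex coordinates at the rates $1/R$ and $(1+1/N)/R$, with $N$ a very large integer. All but two orbits have the same period, which exceeds $\rho^{-2}$. After a small conformal change $\dl_t$ has unit length. Write the metric as $\theta^2+h$, with $\theta$ dual to $\dl_t$. On $S^3\times\R$ put
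\[
G=\theta^2+dy^2+(1+A^2\sigma^2)h .
\]

\emph{Balls.} Here $G=dt^2+dy^2+\phi(y)^2g_{S^2}$, where $\phi$ is convex, $\phi=y$ near $0$, and $\phi=A\sigma$ for $y\geq2w$.

\emph{Cylinders of level $j$.} The coordinates are $t,s,y$ and $\ph\in\R/\mathbb Z$. Fix a function $\beta$ which increases from $0$ to $1$ inside $(-1,0)$, with $\beta'\leq1+\ep$, such that $\beta'$ has only one critical point in $\{\beta'>0\}$. Let $\alpha(s)\geq0$ have compact support and only one critical point in $\{\alpha>0\}$, a nondegenerate maximum with value in $[\ep,\de_j-\ep]$. Given $\ell_0\in[w,L_0]$, put
\[
\lambda(s,t)=\ell_0\exp\big(3\ep+\alpha(s)\beta(t/T_j)-\rho^2t\big),\qquad F(s)=\lambda(s,0),\qquad E=\lambda^2/F^2,
\]
\begin{equation}\label{cyl}
G=dt^2+E\,(2m\,dt\,d\ph+F^2d\ph^2)+ds^2+dy^2+A^2\sigma^2(ds^2+d\ph^2),
\end{equation}
where $|m(s)|\leq e^{-\ep}F(s)$. We require the first three derivatives of $\alpha$ and $m$ to be at most $\rho$ in absolute value. The variable $s$ runs over an interval $[s_-,s_+]$ extended by two end segments of length $\ep$. On these $\alpha=0$ and $m$ is constant. Let $\omega(s)$ vanish on $[s_-,s_+]$, have positive derivative elsewhere, and take the values $\pm1$ at the two ends.

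The circle $\{y=0,\ s,t\text{ constant}\}$ has length $\lambda(s,t)$. A critical point of $\lambda$ satisfies $\alpha\beta'=\rho^2T_j$, and then $\alpha'=0$. So there are exactly two, both nondegenerate: a saddle, whose value is $e^{3\ep+O(\rho)}\ell_0$, and a maximum, at a later time. Near the boundary of the rectangle $[s_-,s_+]\times[-T_j,0]$, and outside it, $\dl_t\lambda<0$.

\smallskip
The \emph{inner part} of a node is $\{|y|\leq3w\}$. For large $A$ the rest is locally close to $\R\times{}$hyperbolic space, with $|y|$ as Busemann function. We cut the node off at $\psi(|y|)=1$ and put feet on it as follows.
\begin{itemize}
\item On the sphere and on a ball, $A$ is chosen after the number and positions of the feet. Near each foot we make the metric exactly $dt^2+{}$hyperbolic by a $t$-invariant perturbation that is much smaller than $\rho$.
\item On a cylinder, $A$ is a bounded constant. The feet lie over an $\ep$-separated $C\ep$-net in $(s_-+\ep,s_+-\ep)\times\R/\mathbb Z$, for the metric $ds^2+4L_0^2d\ph^2$. In the terms of \eqref{cyl} that do not contain $A$ we replace $(s,\ph)$ by $\pi(s,\ph,y)$. Here $\pi=(s,\ph)$ on the inner part and away from the feet, and $\pi$ is constant near each foot for $y\geq4w$.
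\end{itemize}

Freeze $E,m,F$ at their values at some point of a cylinder or neck. Completing the square turns $G$ locally into the product of a line and a \emph{frozen slice}. This slice is nonpositively curved and $\psi$ is convex on it. Indeed, on the inner part of a cylinder it is $dy^2+f_1^2ds^2+f_2^2d\ph^2$, where the $f_i=(c_i^2+A^2\sigma^2)^{1/2}$ are convex and even. On the rest of a cylinder it is almost hyperbolic. On a neck it is $h_0+c^2d\ph^2$, and $(\cosh^2(r/w)+c^2\ph'^2)^{1/2}$ is convex and increasing in $r$. The frozen metrics form a compact family, and $G$ differs from them by $O(\rho)$ in $C^2$ on balls of bounded radius.

\subsection*{Sheets}
The core is an oriented manifold $S=S_0\cup S_1\cup\dots\cup S_j$, $j\leq J$. For $j\geq1$, the \emph{sheet} $S_j$ is a region $\{t_-\leq t\leq t_+\}$ in $\R\times H$, where the slice $H$ consists of balls, cylinders of level $j$ and necks. The functions $t_\pm$ on $H$ have bounded gradients, and
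\[
-T_j-2t_0\leq t_-\leq-T_j-4,\qquad 4\leq t_+\leq 2t_0 .
\]
We call $\{t=t_+\}$ the \emph{top} of the sheet. We extend $\pi$ to $H$ by collapsing balls to vertices and mapping necks to edges by $\ph$.

A sheet is joined to the sphere by necks with $m=F=0$, called \emph{stems}. A stem starts along a long orbit of $\dl_t$ and ends at a ball, called a \emph{hub}. The initial part $\{x\leq0\}$ of a stem, on which $\ph=0$, is its \emph{stub}. The stub exists for all $t$ modulo the period, and the rest of the stem belongs to the sheet. The \emph{face} of a stub is $\{x=0\}$, and its \emph{mouth} is the point $x=r=0$, $t=t_0$. By definition $S_0$ is the sphere node with the stubs of all levels $1,\dots,J$. We place them so that the mouths of each level lie over an $\ep$-dense subset of $S^3=\{y=0\}$.

On every neck of the last sheet $S_J$, stems included, we add to $G$ the term
\begin{equation}\label{last}
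e^{-200L^2\rho t}\,d\ph^2 .
\end{equation}
Its coefficient is at most $4$, because $\de L^2$ is small.

\subsection*{The flow}
On $[-T_j-3t_0,3t_0]$ let $q(t)$ be non-increasing and zero on $[-T_j,0]$, with $q'=-1$ at distance at least $1$ from $[-T_j,0]$. On the stubs of level $j$ extend $q$ periodically, with bounded derivatives, $|q|\leq4t_0$ and $q'\leq\rho$. On a stem of level $j$ choose three functions of $x$:
\begin{itemize}
\item $\zeta_1$ increases from $0$ to $1$ and reaches $1$ before the face;
\item $\zeta_2$ increases from $0$ to $20jt_0$, with $\zeta_2(0)\leq1$ and $\zeta_2'(0)>0$;
\item $\zeta_3\geq0$ has compact support and $\zeta_3(0)>0$.
\end{itemize}
Extend them by constants to the sphere node and to $S_j$, and extend $\omega$ by zero. Put
\[
f=\mu(\zeta_1q+\zeta_2)+\mu^2(\psi+\omega^2),\qquad
X=\dl_t-\mu^2(\nabla^G\psi+\omega\dl_s)-\rho^2\zeta_3\dl_x .
\]
The core carries the metric $e^{2f}G$. The field $X$ points into $S$ along all of $\dl S$ except the tops. The function
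\[
\Theta=\max\{\psi,\ |\omega|,\ \min(\zeta_1,-q')\}
\]
is at least $1$ on $\dl S$, except possibly on the faces of the stubs.

All cutoff functions below have bounded derivatives. Let $\nu$ be a cutoff equal to $1$ on $\{\Theta\leq2/3\}$ and to $0$ on $\{\Theta\geq3/4\}$. On $S\times\{z\in\R^4:|z|\leq2r_0\}$ put
\begin{equation}\label{model}
g=e^{2f+2|z|^2}(G+|dz|^2),\qquad V=X-\nu\,|z|^{-1/2}z\,\dl_z .
\end{equation}
The last term makes orbits reach $z=0$ in finite time. It is $-\nu$ times the gradient of a convex function of $z$. Whenever we differentiate $V$ or its flow, we first round off this convex function in an arbitrarily small ball.

\begin{lemma}\label{kappa}
In \eqref{model} we have $\kappa<e^\ep\rho$. Outside the set $Z=\{\Theta\leq2^{-J-2},\ |z|\leq r_J/2\}$ we have $\kappa<-c$, where $c>0$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
The tensor $E(2m\,dt\,d\ph+F^2d\ph^2)$ lies between $-dt^2$ and $G$. Also $dt^2\leq O(1)G$ and $-2\rho^2\leq\dl_t\log E\leq2\rho$. Hence $\frac12\dl_tG\leq(\rho+O(\rho^2))G$. We have $\operatorname{Hess}\psi\geq-O(\rho)G$ and $\mathcal L_{\omega\dl_s}G\geq0$. So $\frac12\mathcal L_XG\leq(1+O(\mu^2))\rho\,G$. Next,
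\[
V(f+|z|^2)=\mu\zeta_1q'\,(1+O(\mu^2))-\mu^4\big(|\nabla\psi|^2+2\omega^2\omega'\big)-2\nu|z|^{3/2}+O(\rho^2).
\]
Finally, the last term of $V$ does not expand $G+|dz|^2$, apart from a shear $O(r_0^{1/2})$ where $d\nu\neq0$. There $\Theta\geq2/3$, so the negative terms above absorb the shear. Both assertions follow.
\end{proof}

For $0\leq i\leq J$ let $\chi_i$ be a cutoff supported in $\{\Theta\leq2^{-i-1}\}$ and equal to $1$ on $\{\Theta\leq3\cdot2^{-i-3}\}$. Define
\[
N_i=\{\Theta\leq2^{-i-1},\ |z|\leq r_i\chi_i^2\},\qquad U_i=\{|z|\leq r_i\chi_i^2+\eta e^{-f}\}.
\]
Since $|X(r_i\chi_i^2)|\leq\frac12r_i^{1/2}\chi_i$, an orbit can leave $N_i\cup(S\times0)$ only through a top, with $z=0$. Since moreover $Xf<0$ where $\chi_i\neq1$, the field $V$ points strictly into $U_i$ except along the tops.

We turn to the closed geodesics.

\begin{lemma}\label{sym}
There is an absolute constant $c>0$ with the following property. Consider an $S^1$-invariant metric on $\Omega\times S^1$, with $\Omega\subset\R^k$, and a closed geodesic $\ga$ of length at most $3L$. Suppose that, after a linear change of coordinates on the cover, the metric along $\ga$ is Euclidean up to a factor $2$, and the Christoffel symbols satisfy $|\Gamma|\leq c/L$ and $|\dl\Gamma|\leq c/L^2$ there. Then $\ga$ covers a circle $\{p\}\times S^1$, where $p$ is a critical point of the length of the circles. Moreover $\ga$ has the same index and nullity as $p$.
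\end{lemma}

\begin{proof}
For a suitable constant $a$, the periodic Jacobi field $\xi=\dot\ga-a\dl_\ph$ has mean zero in these coordinates. It satisfies $|\ddot\xi|\leq Cc(|\dot\xi|/L+|\xi|/L^2)$. By Wirtinger's inequality $\xi=0$. The index form of a circle splits into Fourier modes. The same inequality shows that it is positive on the non-constant modes. On the constant modes it is the Hessian of the length.
\end{proof}

\begin{lemma}\label{class}
A closed geodesic $\ga$ of length at most $3L$ in $(S,e^{2f}G)$ is of one of two types.
\begin{enumerate}
\item It covers the circle at one of the two critical points of $\lambda$ in a cylinder. It is then nondegenerate, of index $1$ or $2$ respectively.
\item It runs through an entire neck. Its index plus nullity is then at most $1$, and both equal those of the underlying prime geodesic.
\end{enumerate}
There is no such $\ga$ in $S_0$, and none of type (2) meets $S_J$.
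\end{lemma}

\begin{proof}
We first show that the sectional curvature is at most $C/R^2$. Off the inner part of the sphere node it is at most $O(\mu)$. This follows by comparison with the frozen products, and on the inner part of a ball from the fact that $f$ depends only on $t$. On the inner part of the sphere node $f=0$. Put $\phi^2=1+A^2\sigma^2$, so that $\phi''\geq\phi'^2/\phi^3$. The metric $dy^2+\phi^2h$ has curvature at most $C/R^2-\phi'^2/\phi^4$. In this metric $|d\theta|\leq C/R$ and $|\nabla d\theta|\leq C/R^2+C|\phi'|/(R\phi^3)$. O'Neill's formulas and completing the square give the bound.

Let $v$ be the norm of the component of $\dot\ga$ orthogonal to $\dl_t$. Since $\dl_t$ is a unit Killing field up to $O(\mu)$, the function $v^2$ is constant up to $O(\mu)$. Also $1/v$ is bounded. Otherwise $\ga$ would follow an arc of an orbit of $\dl_t$, and a local time function would be strictly monotone along it.

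Outside the inner parts, short arcs of $\ga$ project to curves $C^2$-close to geodesics of the frozen slices. So $|y|$ has no local maximum along $\ga$ in the outer part of a node. Nor can the projection be tangent to a cross-section of a neck, since it would follow this totally geodesic disc out of $S$. Hence $\ga$ either lies in one inner part or runs through an entire neck. If $\ga$ meets a sheet and is not in an inner part, it runs through a neck of that sheet.

In an inner part apply \eqref{zero} to the field $y\dl_y$, or to $\phi\dl_y$ in a ball. This excludes balls and forces $y=0$ in the other nodes. The sphere $S^3$ has no closed geodesic as short as $3L$. In a cylinder Lemma~\ref{sym} applies to $\{y=0\}$, and the $y$-direction contributes positively to the index form. The function $e^f\lambda$ has the same critical points as $\lambda$, because $f$ is constant on the rectangle and $\dl_tf\leq0$. This gives (1).

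Now let $\ga$ run through a neck, so that $v\geq w/4L$. Let $\mathbf n$ be the unit vector along the component of $\dl_t$ normal to $\dot\ga$. Then $|\mathbf n'|\leq C/R$. On an arc $I$ of length about $w/v$ the metric is $O(\mu)$-close to $dt^2+h_0$. Let $\xi$ be a normal field with $\max|\xi|=1$, and let $\xi^\perp$ be its part orthogonal to $\mathbf n$. The index form of $\xi$ is at least
\[
\int|\xi'|^2+\frac1{5L}\min_I|\xi^\perp|^2-\frac{CL}{R^2}.
\]
If this is non-positive, then $\langle\xi,\mathbf n\rangle$ stays within $CL/R$ of $1$ or of $-1$. So the index form is positive on the hyperplane $\int\langle\xi,\mathbf n\rangle=0$. For an iterate, this hyperplane contains all non-trivial isotypic components of the covering group. This gives (2).

Finally, suppose that $\ga$ runs through a neck of $S_J$. There $\int\dot\ph^2\geq1/3L$, so the term \eqref{last} contributes at most $-30L\rho$ to \eqref{zero} for the field $X$. All other terms contribute at most $6L\rho$. This is impossible.
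\end{proof}

\section{Thickenings and the attachment of a sheet}\label{s3}

\begin{definition}\label{thick}
A \emph{thickening} of $S=S_0\cup\dots\cup S_j$ is a Riemannian manifold $(W,g)$ diffeomorphic to $S^3\times D^5$, with a nowhere zero vector field $V$ pointing strictly inward along $\dl W$, such that:
\begin{enumerate}
\item $W$ contains a neighbourhood of $N_j\cup(S\times0)$ in $S\times\R^4$. There $V$ is given by \eqref{model}, and so is $g$, except over the parts $t\geq3$ of the sheets. Elsewhere $V$ is smooth.
\item The parts of the faces of the stubs not attached to sheets lie in $\dl W$, and $N_j$ meets $\dl W$ nowhere else.
\item $\kappa<0$ on the closure of $W\setminus N_J$, and $|V|<e^{(20j+6)t_0\mu}$.
\end{enumerate}
We write $D(W)$ for the largest distance from a point of $W$ to $S^3$, and $\Delta(W)$ for the diameter of $S^3$ as a subset of $W$.
\end{definition}

For example, take $U_0$ over $S_0$, enlarge it slightly beyond $\psi=1$ and round the corners. This is a thickening $W_0$, with $D\leq Cw$ and $\Delta\leq4R$.

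\begin{lemma}\label{conf}
In a thickening, every closed geodesic of length at most $L_0$ lies in $N_J\cap(S\times0)$, and has the same index and nullity as in $S$. An arbitrarily $C^0$-small conformal change near $\dl W$ makes $\dl W$ strictly convex without changing this set of closed geodesics. Both statements remain true if Definition~\ref{thick} is only satisfied with $N_J$ in place of $N_j$.
\end{lemma}

\begin{proof}
By \eqref{zero} the geodesic meets $Z$. If it left $N_J$, it would spend a length at least $c$ where $\kappa<-c$, with $c$ independent of $\rho$. Then $\int\kappa\leq2\rho L_0-c^2<0$. In $N_J$ we have $\mathcal L_{z\dl_z}g\geq4|z|^2g$, so $z=0$. The $z$-directions contribute positively to the index form.

Multiply $g$ by a function of the distance to $\dl W$ which is close to $1$, equals $1$ outside a thin collar, increases towards the boundary, and has a large derivative there. The boundary becomes strictly convex. Since $V$ points inward, $\kappa$ does not increase, so the closed geodesics stay in $N_J$. There the collar lies along the faces of the stubs. It is foliated by strictly convex hypersurfaces, because $\zeta_2'(0)>0$. So no closed geodesic enters it.
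\end{proof}

Letting the conformal change tend to zero, we may use Morse theory for the open sublevel sets $\{\ell<a\}$, $a\leq L_0$, of the loop space of a thickening.

The next two lemmas prepare a family of loops for the attachment of a sheet.

\begin{lemma}\label{push}
In a thickening of $S_0\cup\dots\cup S_{j-1}$, every path of loops of height at most $2L_0$ can be deformed to a smooth one that misses $N_j$. During the deformation no loop gains more than $\ep w$ in length, and constant loops stay constant. The same holds for an arc of length at most $2L_0$ with fixed ends outside $N_j$.
\end{lemma}

\begin{proof}
Parametrize the loops so that their speeds exceed their lengths by at most $\eta$, and divide the parameter circle into $N$ equal intervals. Take a cutoff $\chi$ supported in $\{\chi_{j-1}=1,\ |z|\leq r_{j-1}\}$, at a definite distance from the frontier of this set, and equal to $1$ on a definite neighbourhood of $\{\Theta\leq2^{-j-1}\}\times0$. Replace the coordinate $z$ of each loop by $z+\chi\cdot(\bar z-z)$, where $\bar z$ is the piecewise affine interpolation of $z$.

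On each interval, $\chi$ and the conformal factor in \eqref{model} are almost constant. Affine interpolation does not increase $\int|\dot z|^2$. So for large $N$, independent of $r_j$, the loops gain less than $\ep w/2$.

A small generic translation of $z$, multiplied by $\chi$, makes $z\neq0$ on a smaller neighbourhood of $\{\Theta\leq2^{-j-1}\}\times0$. Now increase $|z|$ radially to $\max(|z|,2r_j\tilde\chi)$, where $\tilde\chi$ is a cutoff on $S$ supported in that neighbourhood and equal to $1$ on $\{\Theta\leq2^{-j-1}\}$. On each interval concerned $z$ is affine, so its direction turns by at most $\pi$. The gain is therefore $O(Nr_j)<\ep w/4$. Finally we smooth the family. For an arc we append the tracks of its ends, which stay outside $N_j$.
\end{proof}

\begin{lemma}\label{dom}
Let $\ga(s,\ph)$ be a smooth path of loops in a Riemannian manifold with a vector field $V$, $|V|<1$. Let $F(s)\geq e^\ep\ell(\ga(s,\cdot))$ be smooth and positive. Reparametrize the loops suitably, and stretch the $s$-interval by any sufficiently large factor. Then there are functions $m(s)$ and $u(s,\ph)$ with $|m|\leq e^{-\ep}F$, $|u|\leq2F$, $|du|\leq6F/\ep$ and $u(s,0)=0$, such that for all $\tau\in\R$ and all tangent vectors $\xi$,
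\[
|\tau V+d\ga(\xi)|^2\leq dt^2+2m\,dt\,d\ph+F^2d\ph^2+ds^2,\qquad\text{where } dt=\tau+du(\xi).
\]
The same holds for a single arc, without $s$, and with $u=0$ at both ends.
\end{lemma}

\begin{proof}
Put $p=\langle V,\ga'\rangle$, $k=(|\ga'|^2-p^2)^{1/2}$, $m=\int p$ and $a=(F^2-m^2)^{1/2}$. Since $(\int k)^2+m^2\leq\ell^2$, we have $a-\int k\geq F-\ell\geq\ep F/2$. Parametrize each loop proportionally to the integral of a smooth function slightly larger than $k+\ep|\ga'|/4$. Then $k+\ep|\ga'|/4<a$ pointwise. Let $u=\int_0^\ph(p-m)$. For $\xi$ tangent to a loop,
\[
|\tau V+d\ga(\xi)|^2\leq(\tau+p\,d\ph)^2+k^2d\ph^2\leq(dt+m\,d\ph)^2+a^2d\ph^2,
\]
and the total inequality is strict for $(\tau,\xi)\neq0$. After stretching, $\dl_s\ga$ and $\dl_su$ are so small that $ds^2$ absorbs the remaining terms.
\end{proof}

The following lemma is the inductive step.

\begin{lemma}\label{attach}
Let $1\leq j\leq J$, and let $W$ be a thickening of $S_0\cup\dots\cup S_{j-1}$ with $D=D(W)\leq1$ and $\Delta=\Delta(W)\leq4R$. Suppose we are given finitely many contractions $P$ of loops of lengths $\ell_P\in[w,L_0]$, and numbers $h_P$ with
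\[
e^{6\ep}|P|\leq h_P\leq e^{\de_j}\ell_P .
\]
Then there are a sheet $S_j$, with one cylinder for each $P$, and a thickening $W'$ of $S_0\cup\dots\cup S_j$, with the following properties.
\begin{enumerate}
\item $W'$ contains a domain $W^-\subset W$ which is a thickening of the old core, with $N_j$ in place of $N_{j-1}$. It can be chosen to contain any given finite collection of Lipschitz families of loops in $W$ with at most two parameters. The flow carries $W'$ into $W^-$ through $e^{\de_j+\ep}$-Lipschitz maps.
\item The two prime geodesics $a_P$ and $d_P$ of type (1) in the cylinder of $P$ satisfy $\ell_P<\ell(a_P)<e^{4\ep}\ell_P$ and $\ell(d_P)=e^{20jt_0\mu}h_P$. There is a contraction $Q$, with the same ends as $P$, that peaks at $a_P$. There is a homotopy with fixed ends from $P$ to $Q$ that peaks at $d_P$.
\item If $j<J$, then $D(W')\leq D+C\ep$ and $\Delta(W')\leq e^{-\de/2}\Delta+C\ep$. If $j=J$, then $D(W')\leq10$ and $\Delta(W')\leq\Delta+\ep$.
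\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the sheet.} Put $c=e^{(20j-14)t_0\mu}$, so that $|V|<c$ on $W$. We apply Lemma~\ref{dom} to the metric $g/c^2$. All paths and arcs below are first pushed off $N_j$ by Lemma~\ref{push}.

For each $P$ take a cylinder with $\ell_0=\ell_P$, and choose $\alpha$ so that the local maximum of $\lambda$ is $h_P$. Parametrize the pushed path by $s$ so that it moves only while $F(s)\geq e^{-\ep}h_P$. Before that it rests at its initial loop, and afterwards at a constant loop. Then $F\geq e^\ep\ell$ throughout, and Lemma~\ref{dom} gives $m$ and $u$. We stretch $s$ enough to meet the requirements of Section~\ref{s2}.

Give each stub of level $j$ a stem and a hub, and put $u=0$ on them. If $j<J$, join each pair of these mouths by an arc of length at most $\Delta+C\ep$. Cut it into pieces of lengths $\ell\in[\ep/2,\ep]$, prolonging it first if it is too short. Each division point gets a ball with $u=0$. Each piece gets a growing neck with $F=e^\ep\ell$, and with $m$ and $u$ from Lemma~\ref{dom}.

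Each foot of a cylinder and each division point now corresponds to a point of $W$. Join this point to a mouth of level $j$ by an arc of constant speed and length $\ell\leq D+C\ep$. The arc gets a static neck leading to the hub of that mouth. On it, solve $u'=p-m$, with $p$ as in the proof of Lemma~\ref{dom}, choosing $m$ so that $u$ has the right values at both ends. Then $|m|\leq t_0$. Put $F^2=m^2+(\ell+w)^2$. The inequality of Lemma~\ref{dom} holds for this arc too.

This defines $H$. Composing $\pi$ with the chosen families and arcs gives a smooth map $\Phi:H\to W\setminus N_j$, which sends each stem and hub to its mouth. Put $t_+=t_0+u\circ\pi$. Put $t_-=-T_j-4-t_0$ on hubs and stems, and $t_-=-T_j-4$ on the other nodes. On the remaining necks let $t_-$ be affine in $\ph$.

\emph{Step 2: the attaching map.} We regard $\Phi$ as a map from the top of $S_j$, and adjust it near each face. Let $x_1$ be the radius of a neck. On $0\leq x\leq x_1$ use a smoothing of the $1$-Lipschitz map
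\[
(x,r,\vartheta)\mapsto\big(\min(x,\eta),\ \min(r,x_1+2\eta-x),\ \vartheta\big),
\]
continued until the radius is zero, and followed by the flow of $X$ up to the face. For very small $x$ the map $\Phi$ is now just this flow. The mouth has moved by an arbitrarily small amount, and we adjust the arcs accordingly.

Let $\hat g$ be the metric at $t=3$, transported to the top by the flow. Consider the linear map that equals $d\Phi$ on the top and sends $X$ to $V$. We claim that it is strictly short from $\hat g$ to $g$. Between $t=3$ and the top we have $X-\dl_t=O(\mu^2)$ and $E=1+O(\rho)$, and the flow distorts $G$ by a factor $1+O(\mu^2)$. Off the stems, Lemma~\ref{dom} therefore bounds the norm of the map with respect to $G$ by $c(1+O(\mu^2))$, while $e^f>e^\mu c$ at $t=3$. On a stem, $f$ at $t=3$ exceeds $f$ at the image point by more than $\mu$. This proves the claim. The claim is stable under $C^1$-small changes of $\Phi$.

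\emph{Step 3: gluing.} Let $\Sigma\subset W$ be the forward orbit of $N_j\cup(S\times0)$, where $S$ is the old core. Outside $N_J$ the speed $|V|$ decreases exponentially along orbits, so the arcs of orbits outside $N_J$ have uniformly bounded duration. Hence $\Sigma$ is compact, and the backward orbit of every point outside $\Sigma$ reaches $\dl W$. Outside $N_j$, the set $\Sigma$ consists of $S\times0$ and orbits issuing from the tops. So there it is a countable union of smooth images of $4$-manifolds.

Now $\dim H=3$ and $\dim W=8$. Perturb $\Phi$, keeping it fixed for very small $x$, and keeping it in the face on the first part of each stem. By general position we can arrange that the perturbed part misses $\Sigma$, and that following orbits backward gives an embedding $H\to\dl W$. We can also arrange that these backward orbits miss the given families of loops, the paths $P$, and their deformations from Lemma~\ref{push}. In a thin neighbourhood of the embedded $H$, push $\dl W$ inward along the orbits until it contains $\Phi(H)$. The result is $W^-$. We have removed an arbitrarily thin neighbourhood of a submanifold of codimension $4$, so distances change arbitrarily little.

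The normal bundle of $\Phi(H)$ in $\dl W^-$ is oriented, and $H$ retracts to the union of a graph and the initial discs of the stems. So $\Phi$ extends to an embedding of a neighbourhood of $H\times0$ in $H\times\R^4$, which is the flow map for very small $x$. Scaling down the $z$-directions, we keep it strictly short.

Take $U_j$ over $S_j$, enlarged slightly beyond the inflow part of $\dl S_j$. Glue it to $W^-$ along the faces and, by $\Phi$, along the top, matching the flows. Round the corners so that $V$ points inward. We have only moved the boundary along the orbits of the smoothed field, so the diffeomorphism type is unchanged.

It remains to define the metric between $t=3$ and the top. Along each orbit, the metric at $t=3$ is strictly larger than the metric of $W^-$ at the top, and $\kappa<0$ at both ends. So we can interpolate smoothly by metrics that decrease strictly along the flow. Where $\Phi$ is the flow map we keep \eqref{model}, and we patch the two choices by a cutoff that is constant on orbits. This gives the thickening $W'$. Every orbit enters $W^-$ within time $T_j+O(1)$, so Lemma~\ref{kappa} gives (1).

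\emph{Step 4: the loops.} In the cylinder of $P$ let $t_*$ be the time of the saddle of $\lambda$. On $[s_-,s_+]\times[t_*,0]$ the circles have lengths $e^{20jt_0\mu}\lambda$. This family peaks at $d_P$. Its restriction to the three sides other than $t=0$ peaks at $a_P$. Under the flow, the circles of the side $t=0$ get shorter and arrive at a small perturbation of the pushed path. That path is joined to $P$ in $W^-$ by loops of length at most $e^{2\ep}|P|$, and at its two ends by loops of length at most $e^{2\ep}\ell_P$. Together these families form a disc. One part of its boundary is $P$, and we let $Q$ be the rest. This proves (2).

\emph{Step 5: distances.} Prolong $S_j$ up to $t=3t_0$, and map the added part into $W^-$ by the flow. The resulting map to $W'$ is $(1+O(\mu))$-Lipschitz for $G$. Let $j<J$. At constant $t$, every point of $S_j$ is within $C\ep$ of the axis of a static neck or stem. From there, move towards the hub with $dt+m\,d\ph=0$. By the choice of $t_-$ this path stays in the prolonged sheet. It reaches $S^3$ after a length at most $D+C\ep$.

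At time $t=-T_j$ the hubs lie over an $\ep$-dense subset of $S^3$, since $\dl_t$ is a Killing field there. At this time a growing neck, together with an adjacent ball, can be crossed in length $e^{\ep-\de_j}\ell+Cw\leq e^{-2\de/3}\ell$. Summing along each chain gives the bound on $\Delta(W')$. If $j=J$, the term \eqref{last} adds at most $2$ to the length of each neck, and each path to $S^3$ above uses two necks. This proves (3).
\end{proof}

\section{Cancellation and length of the shortest closed geodesic}\label{s4}

We first prove Theorem~\ref{cancel}, and then combine it with Lemma~\ref{attach}.

\begin{proof}[Proof of Theorem~\ref{cancel}]
We treat all pairs at once, and write $\ell_\pm=\ell(\ga_\pm)$.

\emph{Step 1: a model for the disc.} The function $F_0(a,\vartheta)=a^3-3a-|\vartheta|^2$ on a large ball $B\subset\R\times\R^i$ has two critical points. They are $(-1,0)$, of index $i+1$ and value $2$, and $(1,0)$, of index $i$ and value $-2$. Map $B$ to the cancelling disc by expanding a small ball about $(-1,0)$ onto the disc and projecting the rest radially to its boundary. We send $(-1,0)$ to $\ga_+$, and the outer part of the ray through $(1,0)$ to $\ga_-$. On this ray $F_0\geq-2$.

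Let $F=\Psi\circ F_0$, where $\Psi'>0$, $\Psi(\pm2)=\ell_\pm$, and $\Psi'$ is very small outside a compact subinterval of $(-2,2)$. Then $F\geq\ell$ on $B$. Equality holds only at the two critical points, which are nondegenerate minima of $F-\ell$. The range of $F$ is arbitrarily close to $[\ell_-,\ell_+]$.

These properties survive a small perturbation of the family that fixes $\ga_\pm$. Since $\dim W\geq8$, we may assume that the maps $B\times S^1\to W$ are embeddings, disjoint from each other and from the other closed geodesics of length at most $3L$. Thicken them to tubes of codimension zero, and add to $F$ a large multiple of the squared normal coordinate. We keep the notation $B$ and $F$.

There is a function $F_1\leq F$ without critical points, equal to $F$ near $\dl B$, with $F_1\geq e^{-4\de}F$. To obtain it, replace $a^3-3a$ on a compact interval by a smaller function with positive derivative. Then fade out this change, slowly in $|\vartheta|$ and monotonically in the normal radius.

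\emph{Step 2: a larger metric.} Parametrize the circles of the tube with constant speed. Then $g=\ell(p)^2d\ph^2+2\varsigma\,d\ph+g'$, where $\varsigma$ and $g'$ involve only the differentials $dp$, $p\in B$. Along $\ga_\pm$ the form $\varsigma$ does not depend on $\ph$, by the geodesic equation. After rotating the circles we may assume that it vanishes there. Then $|\varsigma|^2$ is at most a constant times $F^2-\ell^2$. So for large $K$ the metric
\[
g_1=F^2d\ph^2+K^2|dp|^2
\]
satisfies $g_1\geq g$, with equality only on vectors tangent to $\ga_\pm$. Extend $g_1$ to $W$ with this property, and with $g_1=2g$ outside slightly larger tubes.

The $\ga_\pm$ are geodesics of every convex combination of $g$ and $g_1$, and their index forms increase along this segment of metrics. For iterates of length at most $3L$, the forms at both ends are nondegenerate and have the same index, by Lemma~\ref{sym}. So they are nondegenerate throughout.

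\emph{Step 3: the new metric.} Define $g_z$ for $z\in[-1,5]$ as follows. It is $g$ for $z\leq1/2$. On $[1/2,1]$ it moves along the segment to $g_1$, with positive speed in the open interval. It is constant on $[1,3]$. On $[3,4]$ the function $F$ decreases along the segment to $F_1$. It is constant on $[4,5]$.

Let $\omega_0(z)$ satisfy $\omega_0(0)=0$, $\omega_0'<0$ on $[-1,4]$ and $\omega_0'(5)>0$. Let $\chi(p)$ be a cutoff supported inside the tubes and equal to $1$ near the support of $F-F_1$. On $W\times[-1,5]$ take
\[
dz^2+e^{2\eta'(\chi\omega_0+(1-\chi)z^2)}g_z
\]
with $\eta'$ small. Along geodesics $\ddot z\geq-C\de$. So $z$ varies by less than $1$ on a closed geodesic $\ga$ of length at most $3L$. If $\ga$ lies in $z>0$, it must meet the support of $\chi$, since otherwise $z$ would be convex along it, and strictly so at its maximum.

Suppose that $z>2$ somewhere on $\ga$. Since $K$ is large, $\ga$ stays over one tube. By Lemma~\ref{sym} it is a circle at a critical point of the length of the circles. But there is no such point. Where $\chi=1$ and $z\leq4$, the $z$-derivative is negative. Everywhere else the $p$-derivative is non-zero.

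So $z\leq2$ on $\ga$. As $\eta'\to0$, such geodesics subconverge to a closed geodesic of $dz^2+g_z$. On the limit $z$ is constant and $\dl_zg_z(\dot\ga,\dot\ga)=0$. If $z\leq1/2$, the limit is a closed geodesic of $W$. If $1/2<z<1$, then $g_1=g$ along it, so it covers some $\ga_\pm$. If $z\geq1$, it meets the support of $\chi$ and covers some $\ga_\pm$ by Lemma~\ref{sym}.

In each case the product of the limit with a $z$-interval is totally geodesic for every $\eta'$, and the Jacobi operator normal to this cylinder is nondegenerate. So for small $\eta'$ the geodesic $\ga$ lies in the cylinder, at a critical point of its circumference. Over $\ga_\pm$ there is no critical point. Over any other closed geodesic there is just one, the nondegenerate minimum $z=0$.

The faces $z=-1$ and $z=5$ are strictly convex, and $\dl W\times[-1,5]$ is convex. A $C^\infty$-small conformal change near the boundary makes all faces strictly convex, and by compactness it creates no closed geodesic of length at most $3L$. Rounding the corners gives $W'$ and proves A.

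For B, follow the loop $\ga_-$ from $z=0$ to $z=4$, move along the interval from $a=1$ to $a=-3$, where $F_1$ decreases, and return to $z=0$. The rectangle between this path and the original one gives the homotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We construct thickenings $W_0,\dots,W_J$ by Lemma~\ref{attach}, so that for $j\geq1$:
\begin{itemize}
\item[$(*)$] every closed geodesic of $W_{j-1}$ of length at most $L_{j-1}$ which has index $0$, or has length at least $3L/2$, has a contraction in $W_j$ of height at most $e^{5\ep}$ times its length.
\end{itemize}
At every step we retain all the finitely many paths and homotopies chosen so far, as Lemma~\ref{attach}(1) allows. We write $P^k$ for the family of $k$-fold iterates of a family $P$.

Suppose that $W_j$ has been constructed and $j<J$. We use the local form of the bumpy metric theorem \cite{An}: the prime closed geodesics of length at most $3L$ that pass through a given open set can be made nondegenerate by an arbitrarily small perturbation supported there. Apply it to $G$ in the necks of $S_j$. By Lemmas~\ref{class} and~\ref{conf}, all closed geodesics of length at most $3L$ in $W_j$ are then nondegenerate.

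\emph{Step 1: long geodesics.} Every loop of length $\ell\leq L_j$ in $W_j$ has a contraction of height at most $e^{\de_j+7\ep}\ell$. For $j=0$, shrink $z$ and then $|y|$ to zero, and contract the loop in the almost round sphere. For $j\geq1$, let the loop flow into $W^-$. Then shorten it in $W^-$ to a constant loop or to a geodesic as in $(*)$, and use $(*)$.

The closed geodesics with lengths in $[3L/2,L_j]$ form a compact set of loops in the core. Take a sufficiently fine finite net in this set. For each of its elements choose such a contraction $P$, and put $h_P=e^{6\ep}|P|$.

\emph{Step 2: the new short geodesics form a tree.} Let $j\geq1$. Call a geodesic of type (2) \emph{new} if it meets $S_j$. It is a \emph{minimum} or a \emph{saddle} according as its index is $0$ or $1$. Let $\Pi$ be the space of loops in $W_j$ modulo rotation and reflection. Let $Y\subset\Pi$ consist of the constant loops, the loops in $W^-$, and the circles in the rectangles of the cylinders of $S_j$, together with their iterates and their images under the flow. A superscript $a$ restricts to $\ell<a$.

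For each new prime saddle choose a path that peaks at it, each of whose ends is a new minimum or lies in $Y$. For iterates use the iterated paths. We obtain a graph $\Gamma^a$. Its vertices are the new minima shorter than $a$ and a root representing $Y$. Its edges are the new saddles shorter than $a$.

When $a\leq3L$ passes the length of a closed geodesic, $\Pi^a$ gains one cell of dimension equal to the index. This holds for iterates too, since their negative directions are those of the prime geodesic. The space $Y^a$ gains exactly the cells of the geodesics in $W^-$ and of those of type (1) in $S_j$, because $\dl_t\lambda<0$ along the boundary of each rectangle. By the five lemma,
\[
H_*(\Gamma^a,\text{root})\cong H_*(\Pi^a,Y^a),
\]
compatibly with inclusions. The flow preserves $Y$ and carries $\Pi$ into $Y$. So by Lemma~\ref{attach}(1), the inclusion of level $a$ into level $e^{\de_j+\ep}a$ induces zero on these groups. A cycle in a graph never bounds. Therefore $\Gamma^{5L/2}$ has no cycle. Moreover, each vertex $b$ with $\ell(b)<2L$ is joined to the root by edges of length at most $e^{\de_j+\ep}\ell(b)$.

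Let $\Bb_j$ be the set of prime vertices whose path to the root lies in $\Gamma^{2L}$. It contains all new prime minima of length at most $3L/2$. For $b\in\Bb_j$ let $c_b$ be the first edge of this path, and let $n_b$ be the number of its edges. By uniqueness, the path of an iterate is the iterated path. Hence $c_b$ is prime, and its other end is the root or an iterate $b'^k$ with $b'\in\Bb_j$ and $n_{b'}=n_b-1$. Also, every new prime saddle of length at most $3L/2$ is some $c_b$.

\emph{Step 3: the next sheet.} Let $E_b$ be the chosen path through $c_b$, starting at $b$. If it ends at $b'^k$, put inductively
\[
P_b=E_b\cdot P_{b'}^k .
\]
If it ends in $Y$, prolong it below the level $\ell(c_b)$, first into $W^-$ and then to a constant loop or a geodesic as in $(*)$. Let $P_b$ be $E_b$ followed by the contraction from $(*)$. In both cases $|P_b|\leq e^{\de_j+7\ep}\ell(b)$. Put
\[
h_b=\exp\big(6\ep+\ep n_b/\max_{\Bb_j}n\big)\,|P_b| .
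\]
Then $h_b\leq e^{\de_{j+1}}\ell(b)$, and in the first case $h_b>kh_{b'}$.

Apply Lemma~\ref{attach} to the $P_b$ and to the contractions of Step~1. This gives $W_{j+1}$. Write $a_b$, $d_b$, $Q_b$ for the objects that the lemma attaches to $P_b$. Property $(*)$ holds for $j+1$: a minimum shorter than $3L/2$ is contracted by some $Q_b^k$, and a longer geodesic by moving it in the core to the net and using the $Q$ there.

By Lemma~\ref{attach}(3), for $j<J$ we have $D(W_j)\leq CJ\ep\leq1$ and $\Delta(W_j)\leq4R$, so the induction continues. Also $\Delta(W_{J-1})\leq 4Re^{-(J-1)\de/2}+CJ\ep\leq2$. Hence $\operatorname{diam}W_J\leq23$.

\emph{Step 4: cancellation.} Make $\dl W_J$ strictly convex by Lemma~\ref{conf}. By H.-B.~Rademacher \cite{Ra}, for a generic metric in dimension at least $3$ the prime closed geodesics are simple and pairwise disjoint. So after a small perturbation $W_J$ is regular. The strict inequalities and nondegenerate peaks above persist.

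No geodesic of type (2) meets $S_J$. The geodesics of type (1) coming from Step~1 are longer than $3L/2$. So every prime closed geodesic of length at most $6L/5$ is one of
\[
b,\quad a_b,\quad c_b,\quad d_b\qquad(b\in\Bb_1\cup\dots\cup\Bb_{J-1}),
\]
whose indices are $0,1,1,2$.

The contraction $Q_b$ is a cancelling disc for $(b,a_b)$. Apply Theorem~\ref{cancel} to all these pairs. In the resulting $9$-manifold, $Q_b$ is homotopic to a contraction $\hat Q_b$ of height less than $\ell(b)+\eta$.

Now let $\ell(c_b)\leq6L/5$. If $E_b$ ends at a new minimum $b'^k$, consider the homotopies with fixed ends
\[
\hat Q_b\simeq Q_b\simeq P_b=E_b\cdot P_{b'}^k\simeq E_b\cdot Q_{b'}^k\simeq E_b\cdot\hat Q_{b'}^k .
\]
The second peaks at $d_b$. The third is lower, because $kh_{b'}<h_b$. The first and the last are lower too, since their heights are at most $e^{5\ep}\ell(c_b)<h_b$. The boundary of the resulting disc consists of $\hat Q_b$, $E_b$ and $\hat Q_{b'}^k$, so for small $\eta$ it peaks at $c_b$. This is a cancelling disc for $(c_b,d_b)$.

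If $E_b$ leads to the root, it ends at a constant loop or at a minimum $b'^k$ from an earlier stage, because $\ell(c_b)<3L/2$. Then $P_b=E_b$ or $P_b=E_b\cdot Q_{b'}^k$, and the same argument applies with fewer homotopies. In all cases $\ell(d_b)\leq e^{3\de}\ell(c_b)$.

Apply Theorem~\ref{cancel} to these pairs. Each remaining $d_b$ is longer than the corresponding $c_b$, hence longer than $L$. We obtain a metric on $W=S^3\times D^7$ with strictly convex boundary, diameter at most $50$, and no closed geodesic of length at most $L$. Since $L$ is arbitrary, rescaling proves the theorem for $n=10$, even with diameter at most $1/2$.

For $n>10$, use the distance to $\dl W$ to choose a smooth convex function $\psi:W\to[0,1]$ which equals $1$ exactly on $\dl W$, and is strictly convex with $d\psi\neq0$ there. Take the domain $\{\psi+|z|^2/\eta^2\leq1\}$ in $W\times\R^{n-10}$, with the metric $e^{2|z|^2}(g+|dz|^2)$. Its boundary is strictly convex, and its closed geodesics lie in $z=0$. For small $\eta$ its diameter and volume are at most $1$.
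\end{proof}

\begin{proof}[Proof of Corollary~\ref{closed}]
With $W$ and $\psi$ as above, consider the convex hypersurface
\[
M=\{\Psi=1\}\subset W\times\R^{n-9},\qquad\Psi=\psi+|z|^2/\eta^2,
\]
in the product metric. It is diffeomorphic to $\dl(S^3\times D^7\times D^{n-9})=S^3\times S^{n-3}$. As $\eta\to0$, its volume tends to $0$ and its diameter tends to that of $W$.

A closed geodesic $\ga$ of $M$ has acceleration $-\Lambda\nabla\Psi$ in the product, with $\Lambda\geq0$. If $\Lambda\equiv0$, then $\ga$ is a closed geodesic of a copy of $W$, and is longer than $L$. Otherwise, the equation $\ddot z=-2\Lambda z/\eta^2$ shows that $z$ stays in a plane. Every unit vector $e\in\R^{n-9}$ orthogonal to this plane is tangent to $M$ and parallel along $\ga$. By the Gauss equation, its index form is $-\frac2{\eta^2}\int\Lambda<0$. So the index of $\ga$ is at least $n-11$.
\end{proof}

\end{document}
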